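\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Tube}{Tube}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\val}{val}
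\DeclareMathOperator{\Gal}{Gal}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The loci of good reduction of abelian schemes over $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve of genus at least two over a finite extension of $\Q_p$. We classify the sets that occur as the locus of potentially good reduction of an abelian scheme over $X$. Whatever the reduction type of $X$, they are exactly the quasi-compact open subsets of the associated rigid analytic curve. In particular, every such subset is the potentially crystalline locus of a de Rham local system. The abelian schemes are built from Prym varieties whose degeneration detects the zeros of logarithmic differential forms in characteristic $p$. The last step of the proof uses the resolution of nonsingularities of Mochizuki--Tsujimura.
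\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section: intro}

\noindent This article determines which subsets of a $p$-adic curve can be the locus of potentially good reduction of an abelian scheme. There are two steps.
\begin{enumerate}
\item[(a)] On an arbitrary curve of genus at least two, we construct abelian schemes that degenerate exactly along prescribed components of the stable reduction of the curve.
\item[(b)] Applying this to finite \'etale covers, we obtain the complete list of possible loci.
\end{enumerate}

To state the outcome, let $p$ be any prime and let $K$ be a finite extension of $\Q_p$. For an abelian scheme $\mA$ over a $K$-variety $X$, the \emph{potentially good locus} of $\mA$ is the set of closed points $x\in X$ such that $\mA_x$ has potentially good reduction. By a \emph{quasi-compact open subset} of the rigid space $X^{\rig}$ we mean a finite union of affinoid opens, regarded as a set of closed points.

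\begin{theorem}[Theorem \ref{thm: classification}]\label{mainthm}
Let $X$ be a smooth projective geometrically connected curve of genus at least two over $K$. A set of closed points of $X$ is the potentially good locus of an abelian scheme over $X$ if and only if it is a quasi-compact open subset of $X^{\rig}$.
\end{theorem}

That the locus is quasi-compact open is standard. The new assertion is that there is no other constraint. Note that $X$ is given in advance: we may neither remove points from it nor replace it by a ramified cover.

An abelian variety over a finite extension of $\Q_p$ has potentially good reduction if and only if its $p$-adic Tate module is potentially crystalline \cite{CI, Breuil}. Taking Tate modules in Theorem \ref{mainthm} therefore gives the following.

\begin{corollary}\label{cor: crystalline loci}
Let $X$ be as above and let $U\subset X^{\rig}$ be quasi-compact open. There is a de Rham $\Z_p$-local system on $X$ which is potentially crystalline at a closed point $x$ if and only if $x\in U$.
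\end{corollary}

These results relate to earlier work as follows.
\begin{enumerate}
\item Liu--Zhu \cite{LZ} proved that a $p$-adic local system on a geometrically connected space is de Rham everywhere once it is de Rham at one point. Shimizu \cite[Theorem 10.2]{Shimizu} proved that the potentially crystalline points of a de Rham local system form an open locus. Imai--Mieda \cite{IM} studied potentially good loci on Shimura varieties. Theorem \ref{mainthm} solves the corresponding inverse problem for abelian schemes over curves.

\item When the base has good reduction, there are rigidity theorems under additional hypotheses. Oswal--Shankar--Zhu \cite{OSZ} treat $\ell$-adic local systems with prime-to-$p$ monodromy. Diao--Yao \cite[Theorem 1.1]{DY} treat $p$-adic local systems that are already semistable. See \cite{Duan} for families of curves.

\item Shankar conjectured that no additional hypothesis is needed: on a smooth projective variety with good reduction, a $p$-adic local system that is potentially crystalline at one point should be so at all points. Thus only the loci $\emptyset$ and $X$ would occur. Diao--Yao ask the same question for potentially good reduction in smooth proper families \cite[Question 1.16]{DY}. By Theorem \ref{mainthm}, both statements fail on every curve of genus at least two with good reduction.

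\item Shankar's conjecture is asserted as Theorem 1.5 of the preprint \cite{DY}, and is quoted in \cite{DMY}. Our results contradict that assertion; we do not analyze its proof here. The contradiction already follows from Corollary \ref{cor: Shankar}, which does not use resolution of nonsingularities. There is no conflict with \cite[Theorem 1.1]{DY}, whose semistability hypothesis cannot be met in our examples by extending $K$, nor with the main theorem of \cite{DMY}.
\end{enumerate}

\subsection{Degenerations along components of the stable reduction}

The result of step (a) is the following.

\begin{theorem}[Theorem \ref{thm: tubes}]\label{thm: tubes intro}
Let $Z$ be a smooth projective connected curve of genus at least two over $\Kb$, and let $F$ be a union of irreducible components of its stable reduction. There is an abelian scheme over $Z$ whose fiber at $z\in Z(\Kb)$ has bad reduction if and only if $z$ specializes into $F$.
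\end{theorem}

The proof combines a tame construction with a wild one. Suppose that a finite group $G$ acts freely on a curve $Y$. Following Kodaira \cite{Kodaira} and Parshin \cite{Parshin}, we form cyclic covers branched over a moving orbit $Gy$, and as in \cite{LV} we pass to Prym varieties. An auxiliary twist removes the contribution of the reduction of $Y$ itself. The toric rank of the resulting Prym variety then depends only on how the points of $Gy$ cluster in discs (Proposition \ref{prop: clusters}). The count is similar to the one by cluster pictures for hyperelliptic curves \cite{DDMM}.

We apply this to the maximal abelian cover $Y\to Z$ of exponent $p$. Each class in $H^1(Z,\mu_p)$ determines logarithmic differential forms on the components of the stable reduction of $Z$. We show that the smallest cluster in the fiber over $z$ records exactly which of these forms vanish at the specialization of $z$ (Lemma \ref{lemma: smallest cluster}). The relation between such forms and the splitting of $\mu_p$-torsors on discs is well known; see \cite{Tamagawa, Lepage}. Finally, a theorem of Raynaud \cite{Raynaud} supplies enough logarithmic forms, after a tame cover, to cut out $F$.

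\subsection{Proof of the classification}

Let $U\subset X^{\rig}$ be quasi-compact open. The resolution of nonsingularities of Mochizuki--Tsujimura \cite{MT}, which extends results of Tamagawa \cite{Tamagawa} and Lepage \cite{Lepage}, gives a finite \'etale cover $Z\to X_{\Kb}$ whose stable reduction sees the boundary of $U$. We can arrange that the preimage of the complement of $U$ is one of the sets in Theorem \ref{thm: tubes intro}. Weil restriction from $Z$ to $X$ then finishes the proof. We make no attempt to control the dimension of the abelian scheme.

\subsection*{Outline of the article}
\begin{itemize}
\item In \S\ref{section: skeleta}, we collect what we need about skeleta and Kummer covers.
\item In \S\ref{section: Prym}, we construct the families of Prym varieties and compute their toric ranks.
\item In \S\ref{section: forms}, we relate clusters to logarithmic forms and prove Theorem \ref{thm: tubes intro}.
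\item In \S\ref{section: classification}, we prove Theorem \ref{mainthm}, together with its extension to all smooth curves.
\end{itemize}

\subsection*{Notation and convention}
\begin{itemize}
\item $C$ is the completion of $\Kb$, with ring of integers $\mO_C$ and residue field $k$. Logarithms of absolute values are taken to the base $p$.
\item In \S\S\ref{section: skeleta}--\ref{section: forms}, a \emph{curve} is a smooth projective connected curve of genus at least two over $\Kb$, unless another ground field is specified. We write $Z^{\an}$ for the Berkovich space of $Z_C$.
\item For a prime $\ell$, we write $Z^{(\ell)}\to Z$ for the maximal connected abelian \'etale cover of exponent $\ell$.
\item For an abelian scheme $\mA$ over $Z$, we write $\Bad(\mA)\subset Z(\Kb)$ for the set of points where the fiber does not have good reduction over $\Kb$. If $\pi\colon Z'\to Z$ is finite \'etale, then the fiber of a Weil restriction $\Res_{Z'/Z}\mA'$ at $z$ is the product of the fibers of $\mA'$ over $\pi^{-1}(z)$. Hence
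\begin{equation}\label{eq: operations}
\Bad(\mA_1\times\mA_2)=\Bad(\mA_1)\cup\Bad(\mA_2),\qquad \Bad(\Res_{Z'/Z}\mA')=\pi(\Bad(\mA')).
\end{equation}
\end{itemize}

\section{Skeleta and Kummer covers}\label{section: skeleta}

\noindent This section is preparatory. We recall the structure of analytic curves, produce Kummer classes with prescribed reduction, and use them to improve the skeleton by tame covers.

\subsection{Skeleta}

Let $Z$ be a curve. A \emph{vertex set} is a nonempty finite set $V\subset Z^{\an}$ of points of type $2$ whose complement is a disjoint union of open discs and finitely many open annuli. Vertex sets correspond to semistable models over $\mO_C$. The \emph{skeleton} of $V$ is the graph whose vertices are the points of $V$ and whose edges are the central segments of the annuli. We write $R_e$ for the annulus of an edge $e$. The vertex set and skeleton of the stable model are denoted by $V_Z$ and $\Gamma_Z$.

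A point $v$ of type $2$ has a smooth projective residue curve $\widetilde Z_v$ over $k$, of genus $g(v)$. The points of $\widetilde Z_v(k)$ correspond to the branches of $Z^{\an}$ at $v$. We use the following standard facts; see \cite{BL85, BPR, Ducros}, \cite[\S 9.2]{BLR} for (F2), and \cite[\S 6.3]{Berkovich} for (F4).

\begin{enumerate}
\item[(F1)] Every point of positive genus lies in $V_Z$. Among vertex sets, $V_Z$ is characterized by the inequalities $2g(v)-2+\val(v)>0$, where $\val$ is the valence. The components of $Z^{\an}\setminus\Gamma_Z$ are open discs, which we call \emph{maximal discs}. Every affinoid domain isomorphic to the closed unit disc is a closed subdisc of a maximal disc. We call these the \emph{closed discs of $Z$}.

\item[(F2)] The toric rank of the reduction of an abelian variety over $\Kb$ is additive and invariant under isogeny. It vanishes exactly when the reduction is good. The toric rank of $\Jac(Z)$ is the first Betti number of any skeleton of $Z$.

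\item[(F3)] A unit on the open unit disc has the form $\beta(1+\sum_{i\ge1}a_iT^i)$ with $|a_i|\le1$. A unit on an open annulus has the form $\beta T^r(1+h)$ with $|h|<1$ at every point. If $f$ is a rational function with $|f(v)|=1$, then the order of its reduction at $Q\in\widetilde Z_v(k)$ is the slope of $-\log|f|$ along the branch $Q$.

\item[(F4)] A Galois \'etale cover of an open disc of degree prime to $p$ is split. A Galois cover of degree prime to $p$ which is either \'etale over an open annulus, or branched only at the origin over an open disc, is a disjoint union of covers $t^d=T$.
\end{enumerate}

Let $\pi\colon Z'\to Z$ be a Galois cover of degree prime to $p$. Let $V$ be a vertex set such that the branch points lie in pairwise distinct disc components of $Z^{\an}\setminus V$. By (F4), $\pi^{-1}(V)$ is a vertex set, and its skeleton is the preimage of the skeleton of $V$. The induced maps of residue curves are tame Galois covers. If $\pi$ is \'etale, the Riemann--Hurwitz formula for these maps and (F1) give
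\begin{equation}\label{eq: tame skeleton}
V_{Z'}=\pi^{-1}(V_Z),\qquad \Gamma_{Z'}=\pi^{-1}(\Gamma_Z).
\end{equation}
In that case each maximal disc of $Z'$ maps isomorphically onto a maximal disc of $Z$.

A finite \'etale cover is \emph{split at a point} of $Z^{\an}$ if the number of preimages of the point equals the degree. This is an open condition on the point.

\subsection{Residues and reductions of Kummer classes}

Let $n$ be a prime, possibly equal to $p$. We identify $H^1(Z,\mu_n)=H^1(Z_C,\mu_n)$ with the group of nonzero rational functions $f$ such that $n$ divides $\dv(f)$, modulo $n$-th powers. Let $c$ be the class of $f$.

For $v\in V_Z$, rescale $f$ so that $|f(v)|=1$, and let
\[
\red_v(c)\in k(\widetilde Z_v)^\times/k(\widetilde Z_v)^{\times n}
\]
be the class of its reduction. For an oriented edge $e$ of $\Gamma_Z$, the slope of $-\log|f|$ along $e$ is constant modulo $n$. We call it $\res_e(c)\in\Z/n$.

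By (F3), the order of $\red_v(c)$ modulo $n$ is $\res_e(c)$ at the branch of an outgoing edge $e$, and zero at all other points. Since a principal divisor has degree zero, $\res(c)$ is a \emph{flow}: the sum of its outgoing values at each vertex is zero. If $n\neq p$, the torsor $c$ is split at $v$ if and only if $\red_v(c)$ is trivial, and it is split at a point of $e$ if and only if $\res_e(c)=0$.

\begin{lemma}\label{lemma: lifting}
Let $n$ be any prime.
\begin{enumerate}
\item Every $\Z/n$-valued flow on $\Gamma_Z$ equals $\res(c)$ for some $c\in H^1(Z,\mu_n)$.
\item For each $v\in V_Z$, let $g_v\in k(\widetilde Z_v)^\times$ have divisor divisible by $n$. Then there is $c\in H^1(Z,\mu_n)$ with $\red_v(c)=[g_v]$ for all $v$. It satisfies $\res(c)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a semistable model $\mZ$ over $\mO_C$, the group scheme $\Pic^0_{\mZ/\mO_C}$ of line bundles of multidegree zero is semi-abelian \cite[\S 9.4]{BLR}. Multiplication by $n$ on it is flat, quasi-finite and surjective. Every $k$-point of a flat, quasi-finite, finitely presented $\mO_C$-scheme lifts to an $\mO_C$-point. Therefore $\Pic^0(\mZ)$ is $n$-divisible, and $\Pic^0(\mZ)[n]\to\Pic^0(\mZ_k)[n]$ is surjective.

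(2) Take for $\mZ$ the stable model. The surjection $\Pic^0(\mZ_k)\to\prod_v\Pic^0(\widetilde Z_v)$ has divisible kernel, so it is surjective on $n$-torsion. Hence the flat $\mu_n$-torsors on the curves $\widetilde Z_v$ defined by the $g_v$ come from one flat $\mu_n$-torsor on $\mZ$. Zariski locally this torsor is $t^n=u$ with $u$ a unit, so its generic fiber has the required reductions. Its residues vanish because $n$ divides each $\dv(g_v)$.

(1) Orient the edges, and lift the value of the flow on $e$ to an integer $0\le a_e<n$. Let $\phi$ be the continuous function on $\Gamma_Z$ which vanishes at the vertices and has slope first $a_e$ and then $a_e-n$ along $e$; if $a_e=0$, take $\phi=0$ on $e$. The break points have type $2$. Let $\mZ$ be the semistable model obtained by adding them to $V_Z$.

The function $\phi$ defines a line bundle $\mL$ on $\mZ$ with a trivialization $\mathbf 1$ of its generic fiber such that $-\log\|\mathbf 1\|=\phi$ on $\Gamma_Z$. The degree of $\mL$ on a component is, up to sign, the sum of the outgoing slopes of $\phi$ at the corresponding vertex. This is divisible by $n$. Every multidegree is realized by a combination of sections through smooth points, and $\Pic^0(\mZ)$ is $n$-divisible. Hence $\mL\cong\mM^{\otimes n}$ for some line bundle $\mM$.

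Let $s$ be a nonzero rational section of $\mM$ and write $s^n=f\cdot\mathbf 1$. Then $n$ divides $\dv(f)$ on the generic fiber, and $-\log|f|=-n\log\|s\|-\phi$ on $\Gamma_Z$. Since $\log\|s\|$ has integer slopes, the class of $f^{-1}$ has the given residues.
\end{proof}

\subsection{Improving the skeleton}

A \emph{bridge} is an edge that lies on no cycle. Equivalently, every $\Q$-valued flow vanishes on it. Versions of the next lemma appear in \cite{Looijenga} and \cite{Mochizuki}.

\begin{lemma}\label{lemma: improve}
Let $\ell\neq p$ be a prime and let $Z'=Z^{(\ell)}$.
\begin{enumerate}
\item The graph $\Gamma_{Z'}$ has no bridge.
\item If $\Gamma_Z$ has no bridge and $\ell\ge5$, then every vertex of $\Gamma_{Z'}$ has genus at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $G=\Gal(Z'/Z)$. By \eqref{eq: tame skeleton}, $\Gamma_Z=\Gamma_{Z'}/G$. Let $e$ be an edge of $\Gamma_Z$. As $G$ permutes the edges above $e$ transitively, it suffices to show that one of them is not a bridge.

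If $e$ is not a bridge, choose a rational flow that is nonzero on $e$. Dividing its value on each edge equally among the edges above gives a $G$-invariant flow on $\Gamma_{Z'}$ that is nonzero above $e$.

Suppose that $e$ is a bridge. All residues along $e$ vanish, so $G$ acts freely on the edges above $e$. Let $\Gamma_1,\Gamma_2$ be the components of $\Gamma_Z\setminus e$. By stability, each $\Gamma_i$ contains a cycle or a vertex of positive genus. By Lemma \ref{lemma: lifting}, some $\mu_\ell$-torsor is then non-split at a point of $\Gamma_i$. Thus every component of the preimage of $\Gamma_i$ has a nontrivial stabilizer in $G$, and so meets at least two edges above $e$. Contracting these components gives a finite graph whose edges are those above $e$ and whose valences are all at least two. Such a graph contains a cycle.

(2) By Lemma \ref{lemma: lifting}(1), each edge carries a nonzero residue of some class. If $v'$ lies over $v$, the cover $\widetilde Z'_{v'}\to\widetilde Z_v$ therefore has ramification index $\ell$ over each branch belonging to an edge. Writing $d$ for its degree, we get
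\[
2g(v')-2=d\bigl(2g(v)-2+(1-\tfrac1\ell)\val(v)\bigr).
\]
This is positive by (F1), because $3(1-1/\ell)>2$.
\end{proof}

\section{Prym varieties and clusters}\label{section: Prym}

\noindent The goal of this section is to turn a condition on the relative position of finitely many moving points into the degeneration of an abelian scheme.

Let a finite group $G$ act without fixed points on a curve $Y$, and fix a function $w\colon G\to\Z\setminus\{0\}$. For $J\subset G$, put $w(J)=\sum_{g\in J}w(g)$. For $y\in Y(\Kb)$ and a closed disc $D$ of $Y$, put
\[
G(y,D)=\{g\in G\mid gy\in D\}.
\]

\begin{proposition}\label{prop: clusters}
There is an abelian scheme $\mA_w$ over $Y$ with the following property. A point $y\in Y(\Kb)$ lies in $\Bad(\mA_w)$ if and only if there is a closed disc $D$ of $Y$ such that $G(y,D)$ is nonempty and $w(G(y,D))=0$.
\end{proposition}

\subsection{The family}

\begin{construction}\label{construction: Prym}
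Choose a prime $m\neq p$ with $m>\sum_g|w(g)|$, and let $q\colon Y'=Y^{(m)}\to Y$. We construct a fixed cover and a moving cover of $Y'$.

\emph{The fixed cover.} There is a prime $n\nmid pm$ and a $\mu_n$-torsor $W_2\to Y'$ that is non-split at every point of $\Gamma_{Y'}$. If $\Gamma_{Y'}$ is a single vertex with no edge, this follows from Lemma \ref{lemma: lifting}(2). Otherwise, by Lemma \ref{lemma: improve}(1), some integral combination of cycles is nonzero on every edge. Take $n$ prime to $pm$ and to all its values, and apply Lemma \ref{lemma: lifting}(1). The resulting torsor is non-split along all edges, hence also at all vertices.

\emph{The moving cover.} For $g\in G$, let
\[
\Delta_g=\{(y,y')\mid q(y')=gy\}\subset Y\times Y'.
\]
These divisors are pairwise disjoint and \'etale over $Y$. The divisor $\Delta=\sum_gw(g)\Delta_g$ has relative degree $w(G)\deg(q)$ over $Y$, which is divisible by $m$. It defines a morphism $Y\to\Pic_{Y'}$. Pulling back multiplication by $m$ and taking a component, we obtain a connected finite \'etale cover $S_0\to Y$. On $S_0\times Y'$, the line bundle $\mO(\Delta)$ is the product of an $m$-th power and a line bundle pulled back from $S_0$. On $S=S_0^{(m)}$ the latter has degree divisible by $m$, so it is an $m$-th power as well. Thus
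\[
\mO(\Delta)\cong\mM^{\otimes m}\quad\text{on }S\times Y'.
\]

This isomorphism defines a $\mu_m$-torsor away from $\Delta$. Let $\mW_1$ be the normalization of $S\times Y'$ in it. Since $w(g)$ is prime to $m$, near $\Delta_g$ the scheme $\mW_1$ is obtained by extracting an $m$-th root of a local equation of $\Delta_g$. Hence $\mW_1\to S$ is smooth and projective. Its fibers are connected, since they are totally ramified covers of $Y'$.

\emph{The Prym variety.} Put $\mW=\mW_1\times_{Y'}W_2$. This is a smooth projective family of curves over $S$ with an action of $\mu_m\times\mu_n$. Its fibers are connected because $m\neq n$. Let $N_m$ and $N_n$ be the sums of the elements of $\mu_m$ and of $\mu_n$, acting on $\Pic^0_{\mW/S}$. The endomorphism $(m-N_m)(n-N_n)$ is $mn$ times a rational idempotent. Its image $\mP$ is an abelian subscheme, whose formation commutes with base change. We define
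\[
\mA_w=\Res_{S/Y}\mP.
\]
\end{construction}

\subsection{The toric rank}

\begin{proof}[Proof of Proposition \ref{prop: clusters}]
Fix $s\in S(\Kb)$ with image $y\in Y(\Kb)$. By \eqref{eq: operations}, it suffices to prove that $\mP_s$ has bad reduction exactly under the stated condition on $y$.

Write $W_1$ and $W$ for the fibers of $\mW_1$ and $\mW$ at $s$. The cover $W_1\to Y'$ is branched over $\Lambda=q^{-1}(Gy)$. Give $\lambda\in\Lambda$ the weight $w(\lambda)=w(g)$, where $q(\lambda)=gy$. Decomposing $\Jac(W)$ by the idempotents $N_m/m$ and $N_n/n$ gives an isogeny
\begin{equation}\label{eq: isogeny}
\Jac(W)\times\Jac(Y')\sim\mP_s\times\Jac(W_1)\times\Jac(W_2).
\end{equation}

Call $\mathfrak s\subset\Lambda$ a \emph{cluster} if it has at least two elements and is the intersection of $\Lambda$ with a closed disc of $Y'$. Let $v_{\mathfrak s}$ be the boundary point of the smallest such disc. Let $V$ consist of $V_{Y'}$, the retractions of the points of $\Lambda$ to $\Gamma_{Y'}$, and all the points $v_{\mathfrak s}$. Then $V$ is a vertex set, and the points of $\Lambda$ lie in distinct disc components of its complement. Its skeleton $\Gamma$ is obtained from a subdivision of $\Gamma_{Y'}$ by adding, for each cluster $\mathfrak s$, the vertex $v_{\mathfrak s}$ and one edge $e_{\mathfrak s}$ leading from $v_{\mathfrak s}$ towards $\Gamma_{Y'}$.

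By (F4), the preimages of $\Gamma$ in $W_1$, $W_2$ and $W$ are skeleta. Suppose that a vertex or edge $\sigma$ of $\Gamma$ has $n_1(\sigma)\in\{1,m\}$ preimages in $W_1$ and $n_2(\sigma)\in\{1,n\}$ preimages in $W_2$. Then it has $n_1(\sigma)n_2(\sigma)$ preimages in $W$. Taking Euler characteristics, we deduce from \eqref{eq: isogeny} and (F2) that the toric rank of $\mP_s$ is
\begin{equation}\label{eq: rank}
\sum_{e}(n_1(e)-1)(n_2(e)-1)-\sum_{v}(n_1(v)-1)(n_2(v)-1),
\end{equation}
where $e$ and $v$ run over the edges and vertices of $\Gamma$. Those contained in $\Gamma_{Y'}$ have $n_2=1$ by the choice of $W_2$, so they contribute nothing. The others lie in maximal discs, and have $n_2=n$ by (F4).

Let $B$ be a maximal disc of $Y'$ with coordinate $T$. Since \'etale $\mu_m$-torsors on $B$ are split, $W_1$ is given over $B$ by
\[
t^m=\prod_{\lambda\in\Lambda\cap B}(T-T(\lambda))^{w(\lambda)}.
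\]
So for a cluster $\mathfrak s\subset B$, the cover $W_1$ is split along $e_{\mathfrak s}$ if and only if $m$ divides $w(\mathfrak s)$. As $q$ is injective on $B$, we have $|w(\mathfrak s)|<m$, and the condition says that $w(\mathfrak s)=0$. If $W_1$ is split at $v_{\mathfrak s}$, then it is split along $e_{\mathfrak s}$. Hence \eqref{eq: rank} equals
\[
(m-1)(n-1)\cdot\#\{\mathfrak s\mid w(\mathfrak s)=0\text{ and }W_1\text{ is not split at }v_{\mathfrak s}\}.
\]

This is zero if no cluster has weight zero. Otherwise, let $\mathfrak s$ be a minimal cluster of weight zero. The branches at $v_{\mathfrak s}$ partition $\mathfrak s$ into proper subsets, each of which is a single point or a cluster. Each of these subsets has nonzero weight, by minimality and because $w$ is nowhere zero. So $W_1$ is not split along the corresponding branches, hence not at $v_{\mathfrak s}$, and the toric rank is positive.

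We have shown that $\mP_s$ has bad reduction if and only if some cluster has weight zero. The maximal discs of $Y'$ map isomorphically onto those of $Y$, and a single point never has weight zero. So this is the condition in the statement.
\end{proof}

\section{Degeneration at the zeros of logarithmic forms}\label{section: forms}

\noindent We now apply Proposition \ref{prop: clusters} to the cover $Z^{(p)}\to Z$ and prove Theorem \ref{thm: tubes intro}.

\subsection{Clusters in the maximal abelian cover of exponent $p$}

Let $Z$ be a curve. Put
\[
H=H^1(Z,\mu_p),\qquad Y=Z^{(p)},\qquad G=\Gal(Y/Z).
\]
Kummer theory gives a perfect pairing $G\times H\to\mu_p$.

\begin{definition}\label{defn: evaluation}
Let $z\in Z(\Kb)$. Let $B_z$ be the maximal disc containing $z$, and identify it with $\{|T|<1\}$ so that $T(z)=0$. Represent $c\in H$ by a rational function $f$. Dividing $f|_{B_z}$ by the $p$-th power of a rational function of $T$, we obtain a unit
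\[
u=1+a_1T+a_2T^2+\cdots,\qquad |a_i|\le1.
\]
We define $\ev_z(c)\in k$ to be the residue class of $a_1$. Multiplying $u$ by the $p$-th power of such a unit changes $a_1$ by an element of $p\mO_C$. So $\ev_z\colon H\to k$ is a well-defined homomorphism, and changing $T$ multiplies it by an element of $k^\times$. Put
\[
H_z=\ker(\ev_z)\subset H,\qquad G_z=H_z^{\perp}\subset G.
\]
\end{definition}

\begin{lemma}\label{lemma: smallest cluster}
Let $y\in Y(\Kb)$ lie over $z$.
\begin{enumerate}
\item There is a closed disc $D_0$ of $Y$ containing $y$ with $G(y,D_0)=G_z$.
\item For every closed disc $D$ of $Y$ containing $y$, the set $G(y,D)$ either equals $\{1\}$ or contains $G_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis $c_1,\dots,c_N$ of $H$ such that $c_{r+1},\dots,c_N$ is a basis of $H_z$, and put $\alpha_i=\ev_z(c_i)$. Thus $\alpha_1,\dots,\alpha_r$ are linearly independent over $\F_p$, and the other $\alpha_i$ are zero. Over $B_z$, the cover $Y$ is given by equations $t_i^p=u_i$, with $u_i$ as in Definition \ref{defn: evaluation}.

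We use the usual degeneration of Kummer equations to Artin--Schreier equations \cite{SOS}. Put $\varpi=\zeta_p-1$. Let $E\subset B_z$ be the closed disc $|T|\le|\varpi|^p$, with coordinate $\tau=T/\varpi^p$. On $E$ we have $u_i=1+\varpi^ph_i$, where $h_i\in\mO_C\langle\tau\rangle$ reduces to $\alpha_i\tau$. After the substitution $t_i=1+\varpi x_i$, the equations become
\[
\frac{(1+\varpi x_i)^p-1}{\varpi^p}=h_i.
\]
The left side is a monic polynomial over $\mO_C$ which reduces to $x_i^p-x_i$. So the preimage of $E$ is the generic fiber of a finite \'etale $G$-torsor over $\mO_C\langle\tau\rangle$, whose special fiber is
\[
\{(\tau,x_1,\dots,x_N)\mid x_i^p-x_i=\alpha_i\tau\text{ for all }i\}\subset\mathbb{G}_{a,k}^{N+1}.
\]

This special fiber is a smooth subgroup of dimension one. A nonzero multiple of $\tau$ is not of the form $h^p-h$ with $h\in k[\tau]$, so the first $r$ equations define a connected cover of the line. The components are therefore the fibers of the map $(x_{r+1},\dots,x_N)$ to $\F_p^{N-r}$, and each has stabilizer $G_z$. Each is isomorphic to $\mathbb{A}^1_k$, since a smooth connected unipotent group of dimension one over $k$ is isomorphic to $\mathbb{G}_a$.

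Let $D_0$ be the component of the preimage of $E$ containing $y$. It has a smooth affine formal model with special fiber $\mathbb{A}^1_k$, so it is a closed disc of $Y$ by (F1). Its stabilizer is $G_z$, which proves (1).

The group $G_z$ acts freely on the special fiber. So the points $gy$ with $g\in G_z$ lie in distinct residue classes of $D_0$. A closed disc $D$ containing $y$ either contains $D_0$ or lies in the residue class of $y$. This proves (2).
\end{proof}

\begin{proposition}\label{prop: zero loci}
Assume that $\ev_z\neq0$ for every $z\in Z(\Kb)$. Then for every subspace $H_0\subset H$ there is an abelian scheme $\mA$ over $Z$ with
\[
\Bad(\mA)=\{z\in Z(\Kb)\mid \ev_z(H_0)=0\}.
\]
\end{proposition}

\begin{proof}
For a nontrivial subgroup $J\subset H_0^\perp$, define $w_J\colon G\to\Z\setminus\{0\}$ by
\[
w_J(g)=\begin{cases}1-|J|&\text{if }g=1,\\ 1&\text{if }g\in J\setminus\{1\},\\ |J|&\text{if }g\notin J.\end{cases}
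\]
A nonempty subset of $G$ of weight zero must contain $1$, cannot contain an element outside $J$, and must then contain all of $J$. So $J$ is the only such subset. By Proposition \ref{prop: clusters}, $y\in\Bad(\mA_{w_J})$ if and only if $G(y,D)=J$ for some closed disc $D$, which necessarily contains $y$.

Let $y$ lie over $z$. If $y\in\Bad(\mA_{w_J})$, then $G_z\subset J\subset H_0^\perp$ by Lemma \ref{lemma: smallest cluster}(2). Conversely, suppose that $G_z\subset H_0^\perp$. The group $G_z$ is nontrivial by assumption, so we may take $J=G_z$. Then $y\in\Bad(\mA_{w_J})$ by Lemma \ref{lemma: smallest cluster}(1).

The inclusion $G_z\subset H_0^\perp$ is equivalent to $H_0\subset H_z$. By \eqref{eq: operations}, we may therefore take $\mA=\Res_{Y/Z}\prod_J\mA_{w_J}$.
\end{proof}

\subsection{Logarithmic forms}

For $c\in H$ and $v\in V_Z$, put
\[
\omega_v(c)=\dlog\red_v(c).
\]
This is a rational differential form on $\widetilde Z_v$, additive in $c$. At the branch of an outgoing edge $e$ it has at most a simple pole, with residue $\res_e(c)\in\F_p$. It is regular elsewhere.

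By a \emph{regular logarithmic form} on a smooth projective curve over $k$ we mean a form $\dlog g$ with $\dv(g)$ divisible by $p$. If all residues of $c$ at the edges adjacent to $v$ vanish, then $\omega_v(c)$ is such a form.

\begin{lemma}\label{lemma: evaluation}
Let $c\in H$ and $z\in Z(\Kb)$.
\begin{enumerate}
\item Suppose that $z$ specializes to a smooth point of the stable reduction, corresponding to $Q\in\widetilde Z_v(k)$. Then $\ev_z(c)=0$ if and only if $\omega_v(c)$ vanishes at $Q$.
\item Suppose that $z\in R_e$ for an edge $e$ of $\Gamma_Z$. Then $\ev_z(c)=0$ if and only if $\res_e(c)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $B_z$ is the residue disc of $Q$, and we may choose $T$ lifting a local parameter $\overline T$ at $Q$. With $f$ and $u$ as in Definition \ref{defn: evaluation}, the expansion of the reduction of $f$ in $k(\!(\overline T)\!)$ differs from $\overline u$ by a $p$-th power. Hence $\omega_v(c)=(\overline a_1+\cdots)\,d\overline T$.

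(2) Let $T'$ be a coordinate on $R_e$. By (F3), $c$ is represented on $R_e$ by a unit $\beta T'^{\,r}(1+h)$, where $r\equiv\pm\res_e(c)\pmod p$. Put $a=T'(z)$. The disc $B_z$ has the coordinate $T=T'/a-1$. The supremum of $|h|$ on the circle $|T'|=|a|$, which contains $B_z$, is less than $1$. So $u$ reduces to $(1+\overline T)^r$, and $\ev_z(c)=r$ in $k$.
\end{proof}

To verify the hypothesis of Proposition \ref{prop: zero loci}, we need logarithmic forms without common zeros. We obtain them from the following theorem. The \emph{new part} of a cover is the quotient of its Jacobian by the image of the Jacobian of the base.

\begin{theorem}[{Raynaud \cite[Th\'eor\`eme 4.3.1]{Raynaud}}]\label{thm: Raynaud}
Let $E$ be a smooth projective connected curve of genus at least two over $k$. For every sufficiently large prime $\ell$, there is a connected cyclic \'etale cover $E'\to E$ of degree $\ell$ whose new part is ordinary.
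\end{theorem}

\begin{lemma}\label{lemma: base point free}
Let $E'\to E$ be as in Theorem \ref{thm: Raynaud}, with $\ell\nmid 2p$. Then the regular logarithmic forms on $E'$ have no common zero.
\end{lemma}

\begin{proof}
The cover is defined by a line bundle $L$ of order $\ell$ on $E$. Since the new part is ordinary, the Cartier operator is bijective on
\[
\bigoplus_{i=1}^{\ell-1}H^0(E,\Omega^1_E\otimes L^i)\subset H^0(E',\Omega^1_{E'}).
\]
This subspace is therefore spanned by forms fixed by the Cartier operator, and these are regular logarithmic forms.

Suppose that they all vanish at a point over $Q\in E(k)$. Then $Q$ is a base point of $\Omega_E^1\otimes L^i$ for every $i\not\equiv0\pmod\ell$. By Riemann--Roch, $L^{-i}(Q)\cong\mO(P_i)$ for some point $P_i$, and $P_i\neq Q$ because $L^i$ is nontrivial. We obtain
\[
P_1+P_{-1}\sim2Q,\qquad 2P_1\sim P_2+Q.
\]
In each equivalence the two sides are distinct effective divisors of degree two. A curve of genus at least two has at most one pencil of degree two, so $2Q\sim P_2+Q$. This forces $P_2=Q$, a contradiction.
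\end{proof}

\begin{lemma}\label{lemma: good cover}
Let $Z_0$ be a curve. There is a cover $Z\to Z_0$, which is a composition of connected Galois \'etale covers of degree prime to $p$, with the following properties.
\begin{enumerate}
\item For every $v\in V_Z$, the regular logarithmic forms on $\widetilde Z_v$ have no common zero.
\item If an edge $e$ of $\Gamma_Z$ lies over the edge $e_0$ of $\Gamma_{Z_0}$, then $e$ belongs to a cycle all of whose edges lie over $e_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying Lemma \ref{lemma: improve} twice, we obtain a cover $Z_1\to Z_0$ all of whose vertices have genus at least two. Fix a prime $\ell\nmid2p$ large enough for Theorem \ref{thm: Raynaud} to apply to each of their residue curves, and choose a cover of each residue curve as in that theorem. For $v\in V_{Z_1}$, Lemma \ref{lemma: lifting}(2) gives a class $c_v\in H^1(Z_1,\mu_\ell)$ whose reduction at $v$ defines the chosen cover and whose other reductions are trivial. These classes are linearly independent. Let $Z\to Z_1$ be the fiber product of the corresponding torsors.

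The residue curves of $Z$ are the chosen covers, so (1) follows from Lemma \ref{lemma: base point free}.

All residues of the $c_v$ vanish, so $Z\to Z_1$ is split along every edge, while it has local degree $\ell$ at every vertex. Let $e_1$ be an edge of $\Gamma_{Z_1}$. In the subgraph formed by the edges above $e_1$ and their endpoints, every valence is then at least $\ell$. So this subgraph contains a cycle. The Galois group permutes its edges transitively, which gives (2).
\end{proof}

\subsection{Tubes of components}

For $V_0\subset V_Z$, let $\Tube(V_0)\subset Z^{\an}$ be the union of $V_0$ and of those components of $Z^{\an}\setminus V_Z$ whose closure meets $V_0$. This is the set of points that specialize into one of the components of the stable reduction indexed by $V_0$.

\begin{theorem}\label{thm: tubes}
Let $Z_0$ be a curve and let $V_0\subset V_{Z_0}$. There is an abelian scheme $\mA$ over $Z_0$ with $\Bad(\mA)=\Tube(V_0)\cap Z_0(\Kb)$.
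\end{theorem}

\begin{proof}
Let $Z\to Z_0$ be as in Lemma \ref{lemma: good cover}, and let $V_1\subset V_Z$ be the preimage of $V_0$. By \eqref{eq: tame skeleton}, $\Tube(V_1)$ is the preimage of $\Tube(V_0)$. By \eqref{eq: operations}, it suffices to treat the pair $(Z,V_1)$. Put
\[
H_0=\{c\in H^1(Z,\mu_p)\mid\omega_v(c)=0\text{ for all }v\in V_1\}.
\]
In view of Proposition \ref{prop: zero loci}, we must check three statements for $z\in Z(\Kb)$:
\begin{enumerate}
\item[(i)] if $z\in\Tube(V_1)$, then $\ev_z(H_0)=0$;
\item[(ii)] $\ev_z\neq0$;
\item[(iii)] if $z\notin\Tube(V_1)$, then $\ev_z(H_0)\neq0$.
\end{enumerate}

A class in $H_0$ has residue zero along every edge adjacent to $V_1$. So (i) follows from Lemma \ref{lemma: evaluation}.

For a vertex $v$ and a regular logarithmic form $\omega$ on $\widetilde Z_v$, Lemma \ref{lemma: lifting}(2) gives a class $c(v,\omega)$ whose form at $v$ is $\omega$, whose forms at the other vertices are zero, and whose residues all vanish.

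Suppose first that $z$ specializes to a smooth point $Q\in\widetilde Z_v(k)$. By Lemma \ref{lemma: good cover}(1), we can choose $\omega$ that does not vanish at $Q$. Then $\ev_z(c(v,\omega))\neq0$ by Lemma \ref{lemma: evaluation}(1). If $z\notin\Tube(V_1)$, then $v\notin V_1$, and so $c(v,\omega)\in H_0$.

Suppose now that $z\in R_e$. Take a cycle through $e$ as in Lemma \ref{lemma: good cover}(2). By Lemma \ref{lemma: lifting}(1), there is a class $c$ whose residue is the unit flow around this cycle. Then $\ev_z(c)\neq0$ by Lemma \ref{lemma: evaluation}(2). If $z\notin\Tube(V_1)$, the edge $e_0$ below $e$ has no endpoint in $V_0$, so the cycle avoids $V_1$. Hence $\omega_v(c)$ is a regular logarithmic form for every $v\in V_1$. The class
\[
c-\sum_{v\in V_1}c\bigl(v,\omega_v(c)\bigr)
\]
lies in $H_0$ and still has nonzero residue along $e$. This proves (ii) and (iii) in both cases.
\end{proof}

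The following special case of Theorem \ref{mainthm} needs nothing further.

\begin{corollary}\label{cor: Shankar}
Let $X$ be a curve with good reduction. There is an abelian scheme $\mA$ over $X$ such that $\Bad(\mA)$ is a nonempty finite union of residue discs.
\end{corollary}

\begin{proof}
Let $Z\to X$ be as in Lemma \ref{lemma: good cover}. By \eqref{eq: tame skeleton}, $\Gamma_Z$ is a single vertex $v$, and residue discs of $Z$ map onto residue discs of $X$. By statement (ii) in the previous proof, Proposition \ref{prop: zero loci} applies to $Z$. Let $H_0$ be spanned by $c(v,\omega)$, where $\omega$ is a nonzero regular logarithmic form. We get an abelian scheme over $Z$ that has bad reduction exactly on the residue discs of the zeros of $\omega$. There are finitely many zeros, and there is at least one because $g(v)\ge2$. Now take the Weil restriction to $X$.
\end{proof}

\section{The classification of potentially good loci}\label{section: classification}

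\noindent In this section we deduce Theorem \ref{mainthm} from Theorem \ref{thm: tubes}. The same argument classifies the potentially good loci on every smooth curve, projective or not.

\subsection{Resolution of nonsingularities}

We use the following theorem, stated here in the language of Berkovich spaces. For Mumford curves it is due to Lepage \cite{Lepage}.

\begin{theorem}[Mochizuki--Tsujimura \cite{MT}]\label{thm: RNS}
Let $X$ be a smooth projective connected curve of genus at least two over $\Kb=\overline{\Q}_p$, and let $\xi\in X^{\an}$ be a point of type $2$. There is a connected finite \'etale Galois cover $Z\to X$ such that $\xi$ is the image of a point of $V_Z$.
\end{theorem}

\begin{lemma}\label{lemma: adapted cover}
Let $X$ be as in Theorem \ref{thm: RNS}, and let $U\subset X^{\an}$ be a finite union of strictly affinoid domains. There is a connected finite \'etale cover $\pi\colon Z\to X$ and a subset $V_0\subset V_Z$ such that
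\[
Z^{\an}\setminus\pi^{-1}(U)=\Tube(V_0).
\]
\end{lemma}

\begin{proof}
The set $U$ is the preimage of an open subset of the special fiber of some semistable model. So $U$ is closed, its boundary is a finite set of points of type $2$, and its complement has finitely many components. Let $\Xi$ consist of the boundary of $U$ together with one point of type $2$ from each component of the complement.

Let $\xi\in\Xi$. In the Galois cover given by Theorem \ref{thm: RNS}, all points above $\xi$ are vertices of the stable skeleton. After two further covers as in Lemma \ref{lemma: improve}, all points above $\xi$ have positive genus. By L\"uroth's theorem, this remains true in any further finite cover. Taking a connected \'etale cover $\pi\colon Z\to X$ that dominates these covers for all $\xi\in\Xi$, we get $\pi^{-1}(\Xi)\subset V_Z$ by (F1).

Put $U'=\pi^{-1}(U)$ and $V_0=V_Z\setminus U'$. Let $\Omega$ be a component of $Z^{\an}\setminus V_Z$. It does not meet the boundary of $U'$, so it is contained in $U'$ or disjoint from $U'$. We must show that it is disjoint from $U'$ exactly when its closure meets $V_0$.

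If $\Omega\subset U'$, its closure lies in $U'$ and misses $V_0$. Suppose that $\Omega$ is disjoint from $U'$ and that its closure misses $V_0$. Then $\Omega$ is open and closed in $Z^{\an}\setminus U'$. Since $\pi$ is open and closed, $\pi(\Omega)$ is a component of $X^{\an}\setminus U$. So $\Omega$ contains a point above $\Xi$. Such a point belongs to $V_Z$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

Let $X$ be a smooth geometrically connected curve over $K$, with smooth compactification $\overline X$. Let $g$ be the genus of $\overline X$ and let $r$ be the number of geometric points of $\overline X\setminus X$. Recall that $X$ is \emph{hyperbolic} if $2g-2+r>0$.

\begin{theorem}\label{thm: classification}
Let $X$ be a smooth geometrically connected curve over $K$.
\begin{enumerate}
\item If $X$ is hyperbolic, the potentially good loci of abelian schemes over $X$ are exactly the sets $U\cap X$, where $U$ is a quasi-compact open subset of $\overline X^{\rig}$.
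\item If $X$ is not hyperbolic, the only potentially good loci are $\emptyset$ and $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: every locus has the stated form.} Let $\mA$ be an abelian scheme over $X$. Since $X$ is a regular curve, $\mA$ admits a polarization. Let $N$ be a large integer prime to $p$, and let $X'\to X$ be a connected finite \'etale cover trivializing $\mA[N]$. We obtain a morphism $\psi\colon X'\to M_K$, where $M$ is a fine moduli scheme of polarized abelian schemes with level $N$ structure, quasi-projective over $\mO_K$ \cite[Chapter 7]{MFK}. Polarizations and prime-to-$p$ level structures extend over good reduction. So the fiber at $x'\in X'(\Kb)$ has good reduction if and only if $\psi(x')\in M(\mO_{\Kb})$.

Let $\overline M$ be a projective closure of $M$. Choose a flat projective $\mO_K$-model of the smooth compactification $\overline{X'}$ on which $\psi$ extends to a morphism to $\overline M$. The condition above says that $x'$ specializes into the preimage of $M$, which is open. It therefore defines a quasi-compact open subset of $\overline{X'}^{\rig}$. Its image under the finite flat map to $\overline X^{\rig}$ is again quasi-compact open \cite[\S 5]{BL93}.

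\emph{Step 2: the non-hyperbolic case.} Choose an isomorphism of fields $\Kb\cong\mathbb{C}$. If $X$ is not hyperbolic, the universal cover of $X(\mathbb{C})$ is $\mathbb{C}$ or $\mathbb{P}^1(\mathbb{C})$. The period map of $\mA$ is then constant by Liouville's theorem. So the fibers of $\mA$ at all points of $X(\Kb)$ are isomorphic, and the locus is $\emptyset$ or $X$. Both occur for constant elliptic curves.

\emph{Step 3: existence.} Let $X$ be hyperbolic and let $U\subset\overline X^{\rig}$ be quasi-compact open. Choose a connected finite \'etale cover $X_1\to X_{\Kb}$ whose smooth compactification $\overline{X}_1$ has genus at least two. Such a cover exists by Riemann's existence theorem and the Riemann--Hurwitz formula; if $g\ge2$, take $X_1=X_{\Kb}$.

Apply Lemma \ref{lemma: adapted cover} to the preimage of $U$ in $\overline X_1^{\an}$, and then apply Theorem \ref{thm: tubes}. We obtain a finite \'etale cover $Z\to\overline X_1$ and an abelian scheme over $Z$ that has good reduction exactly at the points above $U$. The preimage $Z^\circ$ of $X_1$ in $Z$ is finite \'etale over $X_{\Kb}$. Restrict the abelian scheme to $Z^\circ$ and take its Weil restriction to $X_{\Kb}$. By \eqref{eq: operations}, the resulting abelian scheme $\mA'$ has good reduction exactly at the points of $X(\Kb)$ that lie in $U$.

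Finally, $\mA'$ descends to $X_{K'}$ for a finite extension $K'/K$. Let $\mA$ be its Weil restriction along $X_{K'}\to X$. The fiber of $\mA$ at $x\in X(\Kb)$ is a product of Galois conjugates of fibers of $\mA'$ at $\Gal(\Kb/K)$-conjugates of $x$. Since $U$ is defined over $K$, this fiber has good reduction if and only if $x$ lies in $U$.
\end{proof}

Theorem \ref{mainthm} is the projective case of Theorem \ref{thm: classification}(1). As a consequence, we can say exactly which sets of points suffice to test potentially good reduction.

\begin{corollary}\label{cor: test sets}
Let $X$ be as in Theorem \ref{mainthm}, and let $\Sigma\subset X(\Kb)$ be stable under $\Gal(\Kb/K)$. The following are equivalent.
\begin{enumerate}
\item Every abelian scheme over $X$ with potentially good reduction at all points of $\Sigma$ has potentially good reduction at all points of $X$.
\item $\Sigma$ is dense in $X(\Kb)$ for the $p$-adic topology.
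\end{enumerate}
\end{corollary}

\begin{proof}
The $\Kb$-points of a quasi-compact open subset form a closed set, so (2) implies (1). Conversely, suppose that $x$ is not in the closure of $\Sigma$. By Riemann--Roch, there is a nonconstant $f\in K(X)$ whose poles are the Galois conjugates of $x$. As $j\to\infty$, the sets $\{|f|>p^j\}$ shrink to these poles. So for large $j$ the affinoid $\{|f|\le p^j\}$ contains $\Sigma$ but not $x$. By Theorem \ref{mainthm} it is a potentially good locus, so (1) fails.
\end{proof}

\end{document}
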